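# The large $n$ limit of the two-matrix model with arbitrary complex potentials and contours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-matrix model with arbitrary complex polynomial potentials and an arbitrary integration cycle. The main result is that the zeros of the biorthogonal polynomials always have a limiting distribution. No symmetry, positivity or regularity is assumed, and critical points are included. The limit lives on finitely many analytic arcs and is described by an irreducible spectral curve with imaginary periods. We characterize it by a uniquely solvable problem for a family of subharmonic functions. We then prove that the free energy converges, in $L^1_{\rm loc}$ of the coefficients of the potentials, to a continuously differentiable function. This gives the limiting distribution of the zeros of the partition function.

## 1. Introduction

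The two-matrix model gives a pair $(M_1,M_2)$ of $n\times n$ Hermitian matrices the weight
$$\exp\big(-N\operatorname{Tr}(V(M_1)+W(M_2)-\tau M_1M_2)\big),$$
where $V$ and $W$ are polynomials. Much of its interest lies in its critical points, such as the Ising point [17] and the $(p,q)$ points of [4]. These typically occur for potentials for which the Hermitian integral diverges, so that the eigenvalues must be integrated over contours in the complex plane. The weight is then complex, and even the existence of a large $n$ limit is in question. In this paper we prove that the limit exists for all complex polynomial potentials and all contours, and we characterize it.

For convergent models with real potentials, Guionnet [14] obtained the limiting eigenvalue distributions by large deviations. If $V$ is even and $W$ is an even quartic, a vector equilibrium problem describes the limit. It underlies the steepest descent analysis in [9, 10, 21] and the study of a critical point by Duits and Geudens [6], who single out the general asymptotic description as an open question. These works rely on positivity. For complex contours, the furthest results we know are those of Duits, Hayford and Lee [7, 8]. They treat the quartic Ising model, including its critical point, starting from an explicit spectral curve.

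More is known for quadratic $W$, which is the one-matrix case. By the theory of Stahl [24] and Gonchar and Rakhmanov [12], the zeros of non-Hermitian orthogonal polynomials follow the equilibrium measure of a contour with the S-property. Such contours exist for polynomial potentials [19]; see also [1]. It has long been expected that in general the limit is governed by an algebraic curve with imaginary periods [5, 11]. Three-sheeted curves were studied in [20], but we know of no general existence theorem for more than two sheets.

Our first main result is such a theorem for the two-matrix model. We replace the S-property by a problem for a family of subharmonic functions and show that it always has a unique solution. The second main result is that this solution gives the limiting zero distribution of the biorthogonal polynomials, for every choice of potentials and contours. The third is the convergence of the free energy. All three are macroscopic statements. We do not obtain strong asymptotics or local scaling limits.

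The proofs use the differential systems of Bertola, Eynard and Harnad [2, 3] and the Riemann-Hilbert problem of Kuijlaars and McLaughlin [18]. The idea of encoding a WKB limit by norms over a valued field comes from Parreau [22] and Katzarkov, Noll, Pandit and Simpson [16]. Our uniqueness argument is modeled on the subharmonicity of the distance between harmonic maps to buildings [13], although no theory of buildings is needed. In contrast to [16], the differential system is not given to us in advance. A substantial part of the work is to show that its coefficients stay bounded.

## 2. Statement of results

### 2.1 Biorthogonal polynomials

Fix integers $d,r\ge1$ with $dr>1$, which excludes only the Gaussian model. Let
$$V(x)=\sum_{i=1}^{d+1}t_ix^i,\qquad W(y)=\sum_{j=1}^{r+1}s_jy^j .$$
After rescaling $x$ and $y$ we may assume that $\tau=1$ and that $W'$ is monic. We fix $t_{d+1}\neq0$ and write $\mathbf t=(t_1,\dots,t_d,s_1,\dots,s_r)\in\mathbb C^{d+r}$.

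Let $\Gamma_0,\dots,\Gamma_d$ be the rays on which $t_{d+1}x^{d+1}>0$, oriented away from $0$, and let $\Gamma$ be their union. Let $H$ be the $r$-dimensional space of complex linear combinations of the rays $y^{r+1}>0$ whose coefficients sum to zero. Throughout the paper we fix a nonzero cycle
$$\kappa=\sum_{l=0}^d\Gamma_l\times\kappa_l,\qquad \kappa_l\in H,\quad \sum_l\kappa_l=0 .$$
Every product of two contours joining valleys of the potentials is equivalent to such a cycle. As in [3], we put
$$\langle f,g\rangle=\int_\kappa f(x)g(y)\,e^{-N(V(x)+W(y)-xy)}\,dx\,dy,\qquad Z_n=\det\big(\langle x^i,y^j\rangle\big)_{i,j=0}^{n-1}.$$
The partition function $Z_n$ is entire in $\mathbf t$. For $\kappa=\mathbb R\times\mathbb R$ it is the Hermitian matrix integral, up to an explicit factor.

There is always a nonzero polynomial $p_n$ with
$$\deg p_n\le n,\qquad \langle p_n,y^j\rangle=0,\quad j=0,\dots,n-1. \tag{2.1}$$
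If $Z_n\ne0$, it has degree $n$ and is unique up to a factor. The polynomials $q_n(y)$ are defined in the same way. Results for $q_n$ follow by exchanging the roles of $x$ and $y$.

### 2.2 A problem for subharmonic functions

Let $\mathcal A$ be the space of affine functions $\lambda:H\to\mathbb C$. It has dimension $r+1$. We write $\dot\lambda$ for the linear part of $\lambda$ and $\mathbf 1$ for the constant function. The cycle enters through a locally constant function $\chi:\mathbb C\setminus\Gamma\to H$ with $\chi_+-\chi_-=\kappa_l$ on $\Gamma_l$.

We recall some facts from the saddle point method, see [23]. For large $x$, let $\eta_1,\dots,\eta_r$ be the solutions of $W'(\eta)=x$, and put $\theta_j=x\eta_j-W(\eta_j)$. Off finitely many curves in the $x$-plane, the steepest descent paths of $xy-W(y)$ through the $\eta_j$ form a basis $c_1(x),\dots,c_r(x)$ of $H$. When $x$ crosses one of these curves, $c_j$ changes by multiples of those $c_k$ with $\operatorname{Re}\theta_k<\operatorname{Re}\theta_j$. We call $x$ *generic* if it is large and lies neither on these curves nor on $\Gamma$.

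Fix $T>0$. For generic $x$ put
$$\phi_0^\infty=-\operatorname{Re}V+T\log|x|,\qquad \phi_j^\infty=-\operatorname{Re}\theta_j-\frac Tr\log|x|,\quad j=1,\dots,r,$$
and define
$$u^\infty_\lambda(x)=\max\{\phi_j^\infty(x):\lambda_j\neq0\},\qquad \lambda_0=\lambda(\chi(x)),\quad\lambda_j=\dot\lambda(c_j(x)). \tag{2.2}$$
On $\Gamma$ the function $\operatorname{Re}V$ dominates all $\operatorname{Re}\theta_j$. Hence neither the jumps of $\chi$ nor those of the $c_j$ affect this maximum. Thus $u_\lambda^\infty$ extends continuously to all large $x$, and locally it is given by (2.2) with fixed $\chi$ and $c_j$.

**Problem 2.1.** *Find functions $u_\lambda:\mathbb C\to[-\infty,\infty)$, $\lambda\in\mathcal A$, not all identically $-\infty$, such that*

1. *each $u_\lambda$ is subharmonic or identically $-\infty$;*
2. *$u_0=-\infty$, $u_{a\lambda}=u_\lambda$ for $a\in\mathbb C^*$, and $u_{\lambda+\lambda'}\le\max(u_\lambda,u_{\lambda'})$;*
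3. *there is a constant $C$ such that $u_\lambda(x)\le u_\lambda^\infty(x)+C$ for all $\lambda$ and all $|x|\ge C$.*

The solution will be expressed through a curve $E(x,y)=0$, where
$$E(x,y)=(y-V'(x))(W'(y)-x)+P(x,y),\qquad \deg_xP<d,\quad\deg_yP<r, \tag{2.3}$$
and the coefficient of $x^{d-1}y^{r-1}$ in $P$ is $(d+1)t_{d+1}T$. For large $x$ the roots of such a polynomial are
$$y_0=V'(x)-\frac Tx+O(x^{-2}),\qquad y_j=\eta_j+\frac T{rx}+O(x^{-1-1/r}), \tag{2.4}$$
uniformly for bounded $\mathbf t$ and $P$.

**Theorem 2.2.** *For every $\mathbf t$ and every $T>0$, Problem 2.1 has a solution. It is unique up to adding one constant to all $u_\lambda$. For a suitable choice of this constant, there is a unique polynomial $E$ of the form (2.3) with the following properties.*

*(a) The curve $E=0$ is irreducible and all periods of $y\,dx$ are imaginary. Let $\phi=-\operatorname{Re}\int y\,dx$, with branches $\phi_i$, be normalized by $\phi_0=\phi_0^\infty+o(1)$ at infinity. Then there is $\ell\in\mathbb R$ such that $\phi_j=\phi_j^\infty+\ell+o(1)$ for $j\ge1$.*

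*(b) Near each point where the roots of $E(x,\cdot)$ are distinct, there is a basis $e_0,\dots,e_r$ of $\mathcal A$ with*
$$u_{\sum a_ie_i}=\max\{\phi_i:a_i\ne0\}.$$

*(c) The function $g=\operatorname{Re}V+u_{\mathbf 1}$ equals $\int\log|x-x'|\,d\mu(x')$, where $\mu$ is a positive measure of mass $T$. Its support is contained in finitely many bounded analytic arcs, and off the support*
$$E\Big(x,\;V'(x)-\int\frac{d\mu(x')}{x-x'}\Big)=0 .$$

*Moreover, $E$ and $\ell$ depend continuously on $(\mathbf t,T)$.*

### 2.3 Limiting zero distribution

**Theorem 2.3.** *Let $N\to\infty$, $n/N\to T>0$ and $\mathbf t_N\to\mathbf t$. Let $p_n$ be any nonzero solution of (2.1) with parameters $\mathbf t_N$. Then*
$$\frac1N\sum_{p_n(x)=0}\delta_x\to\mu$$
*weakly, where $\mu$ is the measure of Theorem 2.2.*

There are no exceptional parameters or subsequences, and double scaling regimes are included. In the cases treated in [6, 10], it follows that $\mu$ is the first component of the vector equilibrium measure. In general, to identify the limit it suffices to exhibit any solution of Problem 2.1.

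### 2.4 Free energy

The free energy need not converge pointwise. For example, if $V$ and $W$ are even and $\kappa$ is odd under $(x,y)\mapsto(-x,-y)$, then $Z_n=0$ for all odd $n$. It does converge in the mean.

**Theorem 2.4.** *Let $N\to\infty$ and $n/N\to T>0$. Then, in $L^1_{\rm loc}(\mathbb C^{d+r})$,*
$$\frac1N\log\Big|\frac{Z_{n+1}}{Z_n}\Big|\to\ell(\cdot,T),\qquad \frac1{N^2}\log|Z_n|\to F:=\int_0^T\ell(\cdot,T')\,dT' .$$
*The function $F$ is plurisubharmonic and of class $C^1$. For $1\le i\le d$ the expectation of $\frac1N\operatorname{Tr}M_1^i$ converges in $L^1_{\rm loc}$, namely*
$$-\frac1{N^2}\frac{\partial}{\partial t_i}\log Z_n\to-2\frac{\partial F}{\partial t_i}=\int x^i\,d\mu(x).$$

Thus the model has no first order phase transitions, even for complex parameters. By the Poincaré-Lelong formula, the zero divisor of $Z_n$, divided by $N^2$, converges to the current $\frac i\pi\partial\bar\partial F$.

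### 2.5 Overview of the rest of the paper

In Section 3 we prove a uniqueness principle for Problem 2.1. In Section 4 we show that the recurrence coefficients are bounded for most $\mathbf t$ and $n$. For such values, a WKB analysis in Section 5 produces a solution. We extend this to all parameters in Section 6, which proves Theorem 2.2. Theorems 2.3 and 2.4 are proved in Section 7.

The letter $C$ denotes constants that may change from line to line. They are uniform for $\mathbf t$ and $n/N$ in bounded sets.

## 3. Spectral curves and a uniqueness principle

### 3.1 Spectral curves

Let $E$ be as in (2.3). The roots $y_1,\dots,y_r$ in (2.4) are permuted cyclically around infinity. If $E$ were reducible, then $y_0$ would be the root of a monic linear factor, and so a polynomial. This is impossible because $T\ne0$. Hence $E$ is irreducible. Let $S$ be the finite set of $x$ for which $E(x,\cdot)$ has a multiple root. The part of the curve above $\mathbb C\setminus S$ is connected.

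We call a closed square $D\subset\mathbb C\setminus S$ *regular* if for each ordered pair $i\neq j$ there is a vertex $x_{ij}$ such that
$$\operatorname{Re}\big((y_i(x)-y_j(x))\,e\big)<0,\qquad x\in D,$$
for both side vectors $e$ issuing from $x_{ij}$. Every point outside $S$ is the center of a regular square: take a small one in general position. Regularity persists under small changes of $E$.

### 3.2 Solutions over a valued field

By a *valued field* we mean a field $\mathbb K\supset\mathbb C$ with a function $\mathrm v:\mathbb K\to[-\infty,\infty)$, finite except at $0$, such that
$$\mathrm v(ab)=\mathrm v(a)+\mathrm v(b),\qquad \mathrm v(a+b)\le\max(\mathrm v(a),\mathrm v(b)),\qquad \mathrm v|_{\mathbb C^*}=0 .$$
Put $\mathcal A_{\mathbb K}=\mathbb K\otimes\mathcal A$.

Suppose that numbers $w_\lambda\in[-\infty,\infty)$ satisfy condition 2 of Problem 2.1 on a finite-dimensional complex vector space. The sublevel sets are subspaces, so there is an *adapted* basis $b_i$, for which $w_{\sum a_ib_i}=\max\{w_{b_i}:a_i\neq0\}$. If the space is $\mathcal A$, we extend $w$ to $\mathcal A_{\mathbb K}$ by
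$$w_{\sum a_ib_i}=\max_i\big(\mathrm v(a_i)+w_{b_i}\big).$$

This extension has a second description. Given $\lambda\in\mathcal A_{\mathbb K}$, choose a basis $a_k$, adapted to $\mathrm v$, of the complex span of the coordinates of $\lambda$. Write $\lambda=\sum a_k\lambda^{(k)}$ with $\lambda^{(k)}\in\mathcal A$. Expanding each $\lambda^{(k)}$ in the $b_i$ gives
$$w_\lambda=\max_k\big(\mathrm v(a_k)+w_{\lambda^{(k)}}\big). \tag{3.1}$$
The decomposition of $\lambda$ does not depend on $w$. Therefore the extension preserves inequalities, and it preserves subharmonicity in a parameter $x$.

**Definition 3.1.** A *$\mathbb K$-solution* consists of a polynomial $E$ of the form (2.3) and real functions $U_\lambda$ on $\mathbb C$, for $0\ne\lambda\in\mathcal A_{\mathbb K}$, with the following properties.

1. The $U_\lambda$ are locally Lipschitz, uniformly in $\lambda$.
2. On each regular square there are a basis $e_i$ of $\mathcal A_{\mathbb K}$ and functions $\phi_i$ with $d\phi_i=-\operatorname{Re}(y_i\,dx)$, such that $U_{\sum a_ie_i}=\max_i(\mathrm v(a_i)+\phi_i)$.
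3. $|U_\lambda-u_\lambda^\infty|\le C$ for all $\lambda$ and all large $x$.

**Proposition 3.2.** *Let $(E,U)$ be a $\mathbb K$-solution. The restriction of $U$ to $\mathcal A$ solves Problem 2.1. Every solution $u$ satisfies $u=U+\delta$ on $\mathcal A_{\mathbb K}$ for a constant $\delta$. Statements (a)–(c) of Theorem 2.2 hold for $E$, and the basis in (b) exists on every regular square.*

*Proof.* Each $U_\lambda$ is continuous, and it is subharmonic off $S$. So it is subharmonic in $\mathbb C$, and the first statement follows.

*Step 1: comparison.* Let $u$ be any solution, and put $\delta(x)=\sup(u_\lambda(x)-U_\lambda(x))$, with the supremum over $0\neq\lambda\in\mathcal A_{\mathbb K}$. On a regular square,
$$\delta=\max_i\,(u_{e_i}-\phi_i).$$
By (3.1) and property 1, $\delta$ is subharmonic off $S$ and locally bounded above. It is bounded above at infinity, and it is not identically $-\infty$. Hence it is a finite constant.

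By the maximum principle, each $u_{e_i}-\phi_i$ either equals $\delta$ throughout the interior of the square or is strictly smaller throughout. In the first case we call the corresponding points $(x,y_i(x))$ of the curve *saturated*.

This notion does not depend on the square. Let $e_i'=\sum_ja_je_j$ and $\phi_i'$ belong to a second square. On the overlap, $\phi_i'=\max_j(\mathrm v(a_j)+\phi_j)$. Each term is harmonic, so it is either identical to $\phi_i'$ or strictly smaller. Only the term $j=i$ has the right differential. Thus the other terms cannot affect whether $u_{e_i'}=\phi'_i+\delta$.

The saturated set is therefore open, closed and nonempty in the curve above $\mathbb C\setminus S$. By irreducibility, every point is saturated. Now let $\lambda=\sum a_ie_i$. For almost every $x$ in the square, the maximum of $\mathrm v(a_i)+\phi_i(x)$ is attained only once, and then the ultrametric inequality gives $u_\lambda(x)=U_\lambda(x)+\delta$. Subharmonic functions that agree almost everywhere are equal, so $u=U+\delta$.

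*Step 2: bases over $\mathbb C$.* Let $u$ be the restriction of $U$. By Step 1 its extension is $U$. On a regular square, (3.1) for $\lambda=e_i$ reads $\phi_i=\max_k(\mathrm v(a_k)+u_{\lambda^{(k)}})$. Choose $k$ that attains the maximum at the center. By the maximum principle it does so on the whole square. We replace $e_i$ by $\lambda^{(k)}\in\mathcal A$ and $\phi_i$ by $u_{\lambda^{(k)}}$.

The formula in (b) now holds wherever the $\phi_i$ are distinct, by the ultrametric inequality. In particular the new $e_i$ are independent. By continuity the formula holds on the whole square.

The multiset $\{\phi_i(x)\}$ is determined by the dimensions of the sublevel sets of $\lambda\mapsto u_\lambda(x)$. Since the $\phi_i$ have distinct differentials, the functions from different squares agree. They define a single-valued function $\phi$ on the curve, so the periods are imaginary. The expansions in (a) follow from (2.4), after a constant is added to $u$. Since $y_i=-2\partial\phi_i$, the polynomial $E$ is determined by $u$.

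*Step 3: the measure.* The function $g$ is subharmonic, and off $S$ it is locally the maximum of some of the functions $\operatorname{Re}V+\phi_i$. Hence $\mu=\frac1{2\pi}\Delta g$ is carried by $S$ and the curves $\phi_i=\phi_j$. By Puiseux expansion, these form finitely many analytic arcs in any bounded set. Elsewhere $2\partial g=V'-y_i$ for some $i$.

It remains to show that $u_{\mathbf 1}=\phi_0$ for large $x$. By property 3, $u_{\mathbf 1}-\phi_0$ is bounded. On a large circle, the functions $\phi_j-\phi_0$ with $j\ge1$ are within this bound only on short arcs around the directions where $\operatorname{Re}(t_{d+1}x^{d+1})=0$. Off these arcs $u_{\mathbf 1}-\phi_0$ vanishes. On each arc all $\phi_j-\phi_0$ are monotone in the same direction, so $u_{\mathbf 1}-\phi_0$ is monotone too. It vanishes at both ends, and therefore on the arc. Thus $g$ is harmonic near infinity and equals $T\log|x|+o(1)$, which proves (c). ∎

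## 4. Estimates for the recurrence coefficients

### 4.1 Recurrence relations

Suppose that no $Z_k$ vanishes, which holds for almost every $\mathbf t$ by Lemma 4.2 below. Take $p_k$ and $q_k$ monic, and put
$$h_k=\langle p_k,q_k\rangle=\frac{Z_{k+1}}{Z_k},\qquad \gamma_k=\frac{h_k}{h_{k-1}},\qquad xp_k=\sum_jQ_{kj}p_j,\qquad yq_k=\sum_j\tilde Q_{kj}q_j .$$
Both matrices have ones on the first superdiagonal and zeros above it. Integration by parts gives
$$\langle xf,g\rangle=\langle f,W'g-g'/N\rangle,\qquad\langle f,yg\rangle=\langle V'f-f'/N,g\rangle. \tag{4.1}$$
This yields the string equations, cf. [2]. For $j\le k$,
$$Q_{kj}=\frac{h_k}{h_j}W'(\tilde Q)_{jk},\qquad \tilde Q_{kj}=\frac{h_k}{h_j}V'(Q)_{jk},\qquad V'(Q)_{k,k-1}=\gamma_k+\frac kN. \tag{4.2}$$
In particular $Q$ has $r$ subdiagonals, with $Q_{k,k-r}=h_k/h_{k-r}$, and $\tilde Q$ has $d$ subdiagonals. Differentiating the determinant $Z_k$ gives
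$$\partial_{t_i}\log h_k=-N(Q^i)_{kk},\qquad \partial_{t_1}\partial_{t_i}\log Z_k=N^2(Q^i)_{k,k-1},\qquad \partial_{t_1}\partial_{s_1}\log Z_k=N^2\gamma_k, \tag{4.3}$$
and the same formulas with $s_j$ and $\tilde Q$.

Let $D_k$ be the largest modulus of $\gamma_k$, of $(Q^i)_{kk}$ and $(Q^i)_{k,k-1}$ for $1\le i\le d$, and of $(\tilde Q^j)_{kk}$ and $(\tilde Q^j)_{k,k-1}$ for $1\le j\le r$. Put
$$B_k=2+\max_{|j-k|\le k_0}D_j ,$$
where $k_0$ is a large integer depending only on $d$ and $r$.

**Lemma 4.1.** *All entries in row $k$ of $Q$ and $\tilde Q$ are bounded by $B_k^C$. Moreover $|\gamma_k|\ge\frac kNB_k^{-C}$.*

*Proof.* For $1\le i\le d$ we have
$$(Q^i)_{kk}=(Q^{i-1})_{k+1,k}+Q_{k,k-i+1}+\sum_{j=0}^{i-2}Q_{k,k-j}(Q^{i-1})_{k-j,k}.$$
The last sum involves only entries $Q_{l,l-j}$ with $j\le i-2$. By induction, the entries $Q_{k,k-j}$ with $0\le j<d$ are polynomials in the quantities that define $B_k$. So are the entries $\tilde Q_{k,k-j}$ with $0\le j<r$.

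Apart from the superdiagonals, no other entries occur in $V'(Q)_{jk}$ and $W'(\tilde Q)_{jk}$ for $j\le k$. So (4.2) gives the first claim. Finally, each term of $V'(Q)_{k,k-1}$ contains an entry $Q_{lj}$ with $j<k\le l$, and by (4.2) this entry contains the factor $\gamma_k$. The last equation in (4.2) now gives $k/N\le|\gamma_k|B_k^C$. ∎

### 4.2 A first lower bound

Bimoments of degree $O(N)$ are bounded by $e^{CN}$. Hence minors of size $O(N)$ formed from them, and their derivatives of bounded order, are bounded by $e^{CN^2}$.

**Lemma 4.2.** *For large $N$ we have $\sup_{|\mathbf t|\le1}|Z_1|\ge e^{-CN}$. For $n/N$ bounded,*
$$\sup_{|\mathbf t|\le1+n/N}|Z_n|\ge\exp(-C^nN^2).$$

*Proof.* Put $\mathbf t=0$, and let $\mathbf m$ be the vector of bimoments $\langle x^i,y^j\rangle$ with $i<d$ and $j<r$. By (4.1), every bimoment is a combination of these, with coefficients polynomial in $1/N$. Indeed, each elimination of $x^d$ or $y^r$ lowers the weighted degree $\frac i{d+1}+\frac j{r+1}$. So $\mathbf m$ solves a linear differential equation in $N$ with bounded coefficients.

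Also $\mathbf m\neq0$. Otherwise all bimoments vanish. Expanding $e^{-Nxy}$, we find that all numbers
$$\sum_l\int_{\Gamma_l}x^ie^{-NV}dx\int_{\kappa_l}y^je^{-NW}dy$$
vanish. This forces $\kappa=0$, because a nonzero cycle in one variable has a nonzero moment (see the invertibility of $\mathcal W$ in Section 5.1). Hence $|\mathbf m|\ge e^{-CN}$. The entries of $\mathbf m$ are derivatives of $Z_1$ divided by powers of $-N$, and Cauchy's estimate gives the first claim.

We continue by induction. Fix $\mathbf t$ with $Z_nZ_{n-1}\ne0$. By (4.1),
$$\frac nNh_{n-1}+h_n=\langle V'p_n,q_{n-1}\rangle=\big\langle p_n,V'(W'-\partial_y/N)\,q_{n-1}\big\rangle .$$
The coefficients of $Z_{n-1}q_{n-1}$ are minors. Multiplying by $Z_{n-1}$, we get
$$|Z_n|\le e^{CN^2}\max_{0\le l<dr}|\langle p_n,y^{n+l}\rangle| .$$

Next let $s_1$ vary, but keep the polynomial $p=p_n$ frozen. Replace $x^n$ by $p$ in the last row of $Z_{n+1}$ and expand along that row:
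$$Z_{n+1}=Z_n\langle p,y^n\rangle+\sum_{j<n}\Delta_j\langle p,y^j\rangle ,$$
where the $\Delta_j$ are minors. Apply $(-\partial_{s_1}/N)^l$ at the original point, where $\langle p,y^j\rangle=0$ for $j<n$. The result is $Z_n\langle p,y^{n+l}\rangle$ plus a combination of the $\langle p,y^{n+i}\rangle$, $0\le i<l$, with coefficients at most $e^{CN^2}$. Solving this triangular system gives
$$|Z_n|^{dr+1}\le e^{CN^2}\max_{0\le l<dr}|\partial_{s_1}^lZ_{n+1}| .$$
By continuity this holds for all $\mathbf t$. Cauchy's estimate with radius $1/N$ completes the induction. ∎

### 4.3 Bounds in the mean

We use two standard facts.

**(P)** Let $f$ be plurisubharmonic on a ball, with $f\le C$ there and $\sup f\ge-M$ on a fixed smaller ball, where $M\ge1$. Then, on compact subsets, $\|f\|_{L^2}$ and the mass of $\Delta f$ are $O(M)$. If plurisubharmonic functions converge in $L^1_{\rm loc}$, then so do their gradients. See [15, Chapters 3 and 4].

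**(CZ)** Let $f$ be integrable on a bounded open set $\Omega\subset\mathbb R^m$, and let $\Delta f$ be a finite measure carried by a closed null set. If $\Omega'\subset\Omega$ has distance at least $\rho$ from $\partial\Omega$, where $\rho\le 1$, then the pointwise second derivatives satisfy
$$\int_{\Omega'}|D^2f|^{1/2}\le C\rho^{-C}\big(\|f\|_{L^1(\Omega)}+|\Delta f|(\Omega)\big)^{1/2}.$$
To see this, write $f$ as a Newton potential plus a harmonic function, and apply the weak type $(1,1)$ inequality [25, Chapter II] to the former.

**Proposition 4.3.** *For every $\sigma$ there is $C$ such that, for large $N$,*
$$\frac1N\sum_{1\le k\le\sigma N}\int_{|\mathbf t|<\sigma}\Big(B_k^{1/2}+\big(\log|\gamma_k|\big)^2\Big)\le C .$$

*Proof.* Put $f_k=N^{-2}\log|Z_k|$, with $f_k=0$ for $k\le0$. Let $f(\mathbf t,T)$ be the function that is piecewise linear in $T$ and equals $f_k$ at $T=k/N$. Then
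$$\partial_Tf=\frac1N\log|h_{\lfloor NT\rfloor}|\quad(T>0),\qquad \partial_T^2f=\frac1N\log|Z_1|\,\delta_0+\frac1N\sum_{k\ge1}\log|\gamma_k|\,\delta_{k/N}.$$
By Lemma 4.2 and (P), $\frac1N\log|Z_1|$ is bounded in $L^2_{\rm loc}$. Define
$$M(\sigma)=2+\frac1N\sum_{1\le k\le\sigma N}\int_{|\mathbf t|<\sigma}\big|\log|\gamma_k|\big| .$$
Summing twice shows that $\|f_k\|_{L^1(|\mathbf t|<\sigma)}\le CM(\sigma)$ for $k\le\sigma N+1$. By (P), the same bound holds for the mass of $\Delta_{\mathbf t}f_k$. So, on $\{|\mathbf t|<\sigma,\ |T|<\sigma\}$, both $\|f\|_{L^1}$ and the total variation of $(\Delta_{\mathbf t}+\partial_T^2)f$ are at most $CM(\sigma)$.

By (4.3), each quantity in $D_k$ is a constant multiple of a second derivative of $f_k$, or of a mixed $(\mathbf t,T)$ derivative of $f$. We apply (CZ) to the $f_k$ and to $f$. For $\sigma_0\le\sigma'<\sigma\le\sigma_0+1$ with $\sigma-\sigma'\ge N^{-1/2}$, we obtain
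$$\frac1N\sum_{k\le\sigma'N}\int_{|\mathbf t|<\sigma'}B_k^{1/2}\le C(\sigma-\sigma')^{-C}M(\sigma)^{1/2}. \tag{4.4}$$
Lemma 4.1 gives
$$\big|\log|\gamma_k|\big|\le C\log B_k+\log^+(N/k). \tag{4.5}$$
Combining these with Jensen's inequality, we get
$$M(\sigma')\le C\log\frac{M(\sigma)}{\sigma-\sigma'} . \tag{4.6}$$

Lemma 4.2 and (P) give $M(\sigma_0+1)\le e^{CN}$, so $M(\sigma_0+\frac12)\le CN$ by (4.6). Put $\sigma_i=\sigma_0+\frac12-2^{-i-1}$. As long as $2^{i+2}\le N^{1/2}$, (4.6) implies
$$M(\sigma_i)\le\tfrac14M(\sigma_{i+1})+C(i+1).$$
Iterating about $\frac12\log_2N$ times yields $M(\sigma_0)\le C$. Since $\sigma_0\ge 1$ is arbitrary, the proposition follows from (4.4) and (4.5). ∎

By summation and the Cauchy-Schwarz inequality, on any fixed ball and for bounded $n/N$ and $n'/N$,
$$\Big\|\frac1N\log|h_n|\Big\|_{L^2}\le C,\qquad\Big\|\frac1N\log\Big|\frac{h_n}{h_{n'}}\Big|\Big\|_{L^1}\le C\Big(\frac{|n-n'|}N\Big)^{1/2}. \tag{4.7}$$

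We call $(N,n,\mathbf t)$ *$L$-good* if $r$ divides $n$, no $Z_k$ vanishes, and
$$B_k\le L\ \text{ for }|k-n|\le k_0,\qquad\frac1N\sum_{k\le n}B_k^{1/2}\le L,\qquad\big|\log|h_n|\big|\le LN .$$
Averaging over $n$ in Proposition 4.3 and applying Markov's inequality gives the following.

**Corollary 4.4.** *Fix $T,\varepsilon>0$ and a ball in $\mathbb C^{d+r}$. For each large $N$ there is $n'\in[NT,N(T+\varepsilon)]$ such that, for all $L\ge1$, the set of $\mathbf t$ in the ball for which $(N,n',\mathbf t)$ is not $L$-good has measure at most $C_\varepsilon L^{-1/2}$.*

## 5. Riemann-Hilbert problem and WKB analysis

### 5.1 A family of entire functions

Define $\mathcal W(x):H\to\mathbb C^r$ by
$$\mathcal W(x)c=\Big(\int_cy^je^{N(xy-W(y))}dy\Big)_{j=0}^{r-1}.$$
Then $\mathcal W'=N\mathcal M\mathcal W$, where $\mathcal M(x)$ is the companion matrix of $W'(y)-x$. For fixed generic $x$, the saddle point method gives
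$$\mathcal W(x)c_j=N^{-1/2}e^{N\theta_j}\big(a_j\,(1,\eta_j,\dots,\eta_j^{r-1})^T+o(1)\big),\qquad a_j\ne0, \tag{5.1}$$
uniformly for nearby $\mathbf t$. Hence $\mathcal W$ is invertible for large $N$. By Gronwall's inequality, $\|\mathcal W^{\pm1}\|\le e^{CN}$ on compact sets.

For a polynomial $p$ and $\lambda\in\mathcal A$ we put
$$\mathbf C_p(x)=\frac1{2\pi i}\sum_l\int_{\Gamma_l}\frac{p(x')e^{-NV(x')}\,\mathcal W(x')\kappa_l}{x'-x}\,dx',\qquad \psi_{p,\lambda}=\lambda(\chi)\,p\,e^{-NV}-\dot\lambda\big(\mathcal W^{-1}\mathbf C_p\big).$$
The jumps on $\Gamma$ cancel and the singularity at $0$ is removable, so $\psi_{p,\lambda}$ is entire. Note that $\psi_{p,\mathbf 1}=pe^{-NV}$.

The vector $\mathbf C_p$ has an asymptotic expansion in $1/x$, with coefficients $-\frac1{2\pi i}\langle x^ip,y^j\rangle$. By (4.1),
$$\langle x^ip,y^j\rangle=\langle p,\;y^{ri+j}+\text{lower order terms}\rangle. \tag{5.2}$$
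Suppose that $|p(x)|\le e^{CN}(1+|x|)^n$ and that $\langle p,y^j\rangle=0$ for $j<n-r$. By (5.2) we may insert the factor $(x'/x)^{\lfloor n/r\rfloor-1}$ in the integral. This gives
$$|\mathbf C_p(x)|\le\frac{e^{CN}|x|^{2-n/r}}{\operatorname{dist}(x,\Gamma)},\qquad|x|\ge1 . \tag{5.3}$$

### 5.2 The differential system

Let $(N,n,\mathbf t)$ be $L$-good, with $n/N$ in a compact subset of $(0,\infty)$. Constants may now depend on $L$. By Lemma 4.1, the $\gamma_k^{\pm1}$ and the entries in rows $k$ of $Q$ and $\tilde Q$ are bounded for $|k-n|\le k_0$.

The recurrence gives $|p_k(x)|\le\prod_{j<n}(|x|+B_j^C)$ for $k\le n$. Since $\log(1+a)\le C_\varepsilon a^\varepsilon$, there is $\varepsilon>0$ such that
$$\frac1N\log|p_k(x)|\le\frac nN\log|x|+C|x|^{-\varepsilon},\qquad|x|\ge1,\quad k\le n. \tag{5.4}$$

Let $Y$ be the $(r+1)\times(r+1)$ matrix with columns $(p_k,\mathbf C_{p_k})$, $k=n,n-1,\dots,n-r$. Up to normalization and transposition, it solves the Riemann-Hilbert problem of [18]. Write
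$$Y=x^\Delta\hat Y,\qquad\Delta=\operatorname{diag}(n,-n/r,\dots,-n/r).$$
By (5.2), $\hat Y$ has an expansion in $1/x$. Its limit has first row $(1,0,\dots,0)$, and its lower right block is anti-triangular with anti-diagonal entries $-h_{n-i}/2\pi i$. As $\det Y$ is entire, we get
$$|\det Y|=(2\pi)^{-r}|h_{n-1}\cdots h_{n-r}| . \tag{5.5}$$
From (5.3), (5.4) and (5.5), for each fixed $x\notin\Gamma$ with $|x|\ge1$,
$$\limsup_{N\to\infty}\frac1N\log\|\hat Y(x)^{\pm1}\|\le C, \tag{5.6}$$
with $C$ independent of $x$. We consider the row vectors
$$\boldsymbol\psi_\lambda=(\psi_{p_n,\lambda},\dots,\psi_{p_{n-r},\lambda})=\big(\lambda(\chi)e^{-NV},\,-\dot\lambda\circ\mathcal W^{-1}\big)\,x^\Delta\hat Y. \tag{5.7}$$

**Lemma 5.1.** *There is a polynomial matrix $A_N$, of bounded degree and with bounded coefficients, such that $\boldsymbol\psi_\lambda'=-N\boldsymbol\psi_\lambda A_N$ for all $\lambda$. The polynomial $\det(y-A_N(x))$ has the form (2.3) with $T=n/N$.*

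*Proof.* If $\langle p,y^j\rangle=0$ for $j<r$, then $\mathbf C_p=O(x^{-2})$. So $x\mathbf C_p$ and $\mathbf C_p'-N\mathcal M\mathbf C_p$ decay at infinity, and they are determined by their jumps. This gives
$$x\psi_{p,\lambda}=\psi_{xp,\lambda},\qquad\psi_{p,\lambda}'=\psi_{p'-NV'p,\lambda}.$$
By (4.1),
$$V'p_k-\frac1Np_k'=\sum_{j=k-1}^{k+d}\tilde Q_{jk}\frac{h_k}{h_j}\,p_j .$$
We use the recurrence to express the terms with $j>n$ and $j=n-r-1$ through those with $n-r\le j\le n$. The only division is by $Q_{n-1,n-1-r}=\gamma_{n-1}\cdots\gamma_{n-r}$. This proves the first claim.

By (5.7),
$$\hat YA_N\hat Y^{-1}=\operatorname{diag}(V',\mathcal M)-\frac\Delta{Nx}+O(x^{-2}).$$
The matrix $\mathcal M$ is diagonalized by a Vandermonde matrix of condition number $O(|x|^{1-1/r})$. So the eigenvalues of $A_N$ are $V'-\frac n{Nx}+o(1/x)$ and $\eta_j+\frac n{rNx}+o(1/x)$. Comparing their elementary symmetric functions with those of $V',\eta_1,\dots,\eta_r$ gives the degree bounds in (2.3). The first eigenvalue gives the top coefficient of $P$. ∎

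### 5.3 The WKB limit

The next lemma is classical [26], and we include the short proof.

**Lemma 5.2.** *Let $A_N\to A$, and let $D$ be a regular square for $\det(y-A(x))$. The system $\boldsymbol\psi'=-N\boldsymbol\psi A_N$ has a fundamental matrix*
$$\operatorname{diag}\big(e^{-N\int y_i\,dx}\big)\,G_N(x),\qquad \|G_N^{\pm1}\|\le e^{o(N)}\ \text{ uniformly on }D.$$

*Proof.* Pass to the inverse matrix and diagonalize $A$ holomorphically on $D$. The system becomes $Z'=N(\Lambda+R_N)Z$, with $\Lambda=\operatorname{diag}(y_i)$ and $R_N\to0$ uniformly. We look for
$$Z=(I+X)\exp\Big(N\int(\Lambda+\Lambda_1)\,dx\Big),$$
where $X$ is off-diagonal and $\Lambda_1$ is the diagonal part of $R_N(I+X)$. It suffices to solve
$$X_{ij}(x)=N\int_{x_{ij}}^xe^{N\int_{x'}^x(y_i-y_j)}\big(R_N(I+X)-X\Lambda_1\big)_{ij}(x')\,dx',$$
with integration along segments. Since $D$ is regular, the exponential is at most $e^{-cN|x-x'|}$ for some $c>0$. For large $N$ the right-hand side is therefore a contraction on the unit ball of bounded holomorphic functions. Its fixed point is $o(1)$, and so is $\Lambda_1$. ∎

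**Proposition 5.3.** *Consider a sequence of $L$-good triples with $N\to\infty$, $n/N\to T>0$ and $\mathbf t_N\to\mathbf t$. Then there is a $\mathbb K$-solution for $(\mathbf t,T)$, for some valued field $\mathbb K$. Moreover,*
$$\frac1N\log|h_n|\to\ell,\qquad\frac1N\sum_{k<n}(Q^i)_{kk}\to\int x^i\,d\mu,\quad1\le i\le d .$$

*Proof.* By Proposition 3.2 the claimed limits do not depend on the $\mathbb K$-solution, so we may pass to subsequences. Assume that $A_N\to A$, and put $E=\det(y-A)$.

Fix a free ultrafilter $\mathcal U$. For a complex sequence $a=(a_N)$ put $\mathrm v(a)=\lim_{\mathcal U}\frac1N\log|a_N|$. The sequences with $\mathrm v<\infty$, modulo those with $\mathrm v=-\infty$, form a valued field $\mathbb K$. For $\lambda=(\lambda_N)\in\mathcal A_{\mathbb K}$ define
$$U_\lambda(x)=\lim_{\mathcal U}\frac1N\log|\boldsymbol\psi_{\lambda_N}(x)| .$$
By (5.1), (5.6) and (5.7), at generic $x$ this is well defined and $|U_\lambda-u_\lambda^\infty|\le C$. By Lemma 5.1 and Gronwall's inequality, it is well defined everywhere and locally Lipschitz, uniformly in $\lambda$. This gives properties 1 and 3 of Definition 3.1.

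On a regular square, the rows of the fundamental matrix of Lemma 5.2 are of the form $\boldsymbol\psi_{e_{i,N}}$. The sequences $e_{i,N}$ define a basis of $\mathcal A_{\mathbb K}$ with property 2. So $(E,U)$ is a $\mathbb K$-solution.

By Proposition 3.2, $U=u+\delta$, where $u$ is normalized as in Theorem 2.2. For $\lambda=\mathbf 1$ this says that
$$\lim_{\mathcal U}\frac1N\log\max_{0\le i\le r}|p_{n-i}(x)|=g(x)+\delta ,$$
locally uniformly. The right-hand side is $T\log|x|+\delta+o(1)$ at infinity, so (5.4) gives $\delta\le0$. By Jensen's formula, the mean of $\log|p_n|$ over $|x|=\rho$ is at least $n\log\rho$. Hence $\delta=0$.

Now take a generic $x$ and a basis $e_i\in\mathcal A$ as in Theorem 2.2(b). Let $\Psi$ be the matrix with rows $\boldsymbol\psi_{e_i}(x)$. Since $U=u$ on all of $\mathcal A_{\mathbb K}$, the matrix $\operatorname{diag}(e^{-N\phi_i})\Psi$ and its inverse are $e^{o(N)}$ along $\mathcal U$. So $\frac1N\log|\det\Psi|$ tends to $\sum_i\phi_i$. Computing the determinant from (5.1), (5.5) and (5.7) instead, we obtain
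$$\sum_{i=0}^r\phi_i=-\operatorname{Re}V-\sum_{j=1}^r\operatorname{Re}\theta_j+r\lim_{\mathcal U}\frac1N\log|h_n| .$$
Letting $x\to\infty$ shows that the last limit is $\ell$.

Finally, regard $w=p_n'/(Np_n)$ and $\mathbf R=(p_n,\dots,p_{n-r})/p_n$ as series in $1/x$. For $\lambda=\mathbf 1$ the differential system reads
$$\frac1N\mathbf R'=\mathbf R\,(V'-w-A_N).$$
By the recurrence, any prescribed number of initial coefficients of $\mathbf R$ is bounded, if $k_0$ was chosen large enough. The first component of the equation gives the same for $w$. In the limit, $E(x,V'-w)$ thus vanishes to high order in $1/x$. As $w=O(1/x)$, the series $V'-w$ agrees with $y_0$ up to and including the term $x^{-d-1}$.

By Theorem 2.2(c), the $i$-th power sum of the zeros of $p_n$, divided by $N$, therefore tends to $\int x^id\mu$ for $i\le d$. These zeros are the eigenvalues of the upper left $n\times n$ block of $Q$. So the power sum is $\sum_{k<n}(Q^i)_{kk}+O(1)$. ∎

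## 6. Solvability of Problem 2.1

*Proof of Theorem 2.2.* By Corollary 4.4 and Proposition 5.3, a $\mathbb K$-solution exists for a dense set of parameters $(\mathbf t,T)$. For these, Proposition 3.2 gives all claims except continuity. Let $(\mathbf t_m,T_m)\to(\mathbf t,T)$ be parameters that admit a $\mathbb K$-solution, with normalized solutions $u^m$, polynomials $E_m$ and $P_m$, and measures $\mu_m$. We show that $(\mathbf t,T)$ admits one too.

*Step 1: the curves are bounded.* Suppose that $\|P_m\|\to\infty$ along a subsequence. We may assume that $P_m/\|P_m\|\to P_*\ne0$. We may also assume that the Cauchy transforms of the $\mu_m$ converge almost everywhere to the Cauchy transform $\mathcal C$ of a finite measure. Dividing the equation in Theorem 2.2(c) by $\|P_m\|$ gives
$$P_*\big(x,V'(x)-\mathcal C(x)\big)=0\quad\text{for almost every }x .$$
We have $|\mathcal C|\le1$ on a set of positive measure outside every disk. But the numbers $i+dj$ with $0\le i<d$ are distinct. So one monomial dominates in $P_*(x,V'(x)+O(1))$, which cannot vanish for large $x$. This is a contradiction.

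*Step 2: the solutions are locally bounded.* Pass to a subsequence with $E_m\to E$. The limit has the form (2.3), so it is irreducible. Every point of its curve above $\mathbb C\setminus S$ can be joined to infinity on the branch $y_0$ by a path above $\mathbb C\setminus S$. We integrate along nearby paths on the curves $E_m=0$ and use the uniformity in (2.4). This shows that the functions $\phi^m$ converge, and that the constants $\ell_m$ converge.

By Theorem 2.2(b), each value $u^m_\lambda(x)$ is one of the $\phi_i^m(x)$, and $|\nabla u^m_\lambda|\le\max_i|y_i^m|$. So the $u_\lambda^m$ are locally bounded and locally Lipschitz, uniformly in $m$ and $\lambda\ne0$.

*Step 3: the estimate at infinity is uniform.* Take $R$ large, independent of $m$. On $|x|\ge R$, both $u^m$ and the model $u^{\infty,m}$ locally have adapted bases with harmonic values. As in the proof of Proposition 3.2, the functions
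$$\sup_{\lambda\neq0}\,(u_\lambda^m-u_\lambda^{\infty,m}),\qquad\sup_{\lambda\ne0}\,(u_\lambda^{\infty,m}-u_\lambda^m)$$
are subharmonic there. They are bounded, so they do not exceed their maxima on $|x|=R$. By Step 2 these maxima are bounded in $m$.

*Step 4: the limit.* Let $\mathbb K$ be the field of complex sequences modulo a free ultrafilter $\mathcal U$, with $\mathrm v=0$ on $\mathbb K^*$. For $\lambda=(\lambda_m)$ put $U_\lambda=\lim_{\mathcal U}u^m_{\lambda_m}$. Step 2 gives property 1 of Definition 3.1.

A regular square for $E$ is regular for $E_m$ when $m$ is large. The bases given by Proposition 3.2 on that square define a basis of $\mathcal A_{\mathbb K}$ with property 2. At a generic $x$, the models $u^{\infty,m}$ and $u^\infty$ share an adapted basis for large $m$, so Step 3 gives property 3.

Thus $(E,U)$ is a $\mathbb K$-solution, and every $(\mathbf t,T)$ admits one. The argument also shows that every subsequence of $(E_m,\ell_m)$ has a further subsequence converging to the unique pair $(E,\ell)$ of the limiting parameters. This proves continuity. ∎

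## 7. Proofs of the limit theorems

### 7.1 Proof of Theorem 2.3

Normalize $p_n$ by $\max_{|x|=1}|p_n|=1$, so that $|p_n(x)|\le\max(1,|x|)^n$. By compactness [15, Chapter 3], every subsequence has a further subsequence along which $\frac1N\log|p_n|$ converges in $L^1_{\rm loc}$ to a subharmonic function $\tilde g$. It suffices to show that $\tilde g-g$ is constant.

By (5.3) and the bound on $\mathcal W^{-1}$,
$$\log|\psi_{p_n,\lambda}(x)|\le CN+\log^+\frac1{\operatorname{dist}(x,\Gamma)}$$
on compact subsets of $|x|\ge1$. The last term is locally integrable. So the sub-mean value inequality and the maximum principle show that $\frac1N\log|\psi_{p_n,\lambda}|$ is locally uniformly bounded above in $\mathbb C$.

Let $\tilde u_\lambda$ be the upper semicontinuous regularization of $\limsup\frac1N\log|\psi_{p_n,\lambda}|$ along the subsequence. Each $\tilde u_\lambda$ is subharmonic or identically $-\infty$, and $\tilde u_{\mathbf 1}=\tilde g-\operatorname{Re}V$. Condition 2 of Problem 2.1 holds because $\psi_{p_n,\lambda}$ is linear in $\lambda$.

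At generic $x$, expand $\mathcal W^{-1}\mathbf C_{p_n}$ in the basis $c_j$. By (5.1) and (5.3), the $j$-th coefficient is at most $e^{N(\phi_j^\infty+C+o(1))}$. Also $|p_ne^{-NV}|\le e^{N(\phi_0^\infty+o(1))}$. Hence $\tilde u_\lambda\le u_\lambda^\infty+C$ for almost all large $x$, and therefore for all large $x$.

So $\tilde u$ solves Problem 2.1, and by Theorem 2.2 the difference $\tilde g-g$ is constant. Taking Laplacians gives vague convergence of the zero counting measures to $\mu$. Their masses are at most $n/N\to T=\mu(\mathbb C)$, so the convergence is weak. ∎

### 7.2 Proof of Theorem 2.4

Fix a ball and $\varepsilon>0$, and let $n'$ be as in Corollary 4.4. For fixed $L$ we have
$$\frac1N\log|h_{n'}|-\ell(\mathbf t,n'/N)\to0,$$
uniformly over those $\mathbf t$ for which $(N,n',\mathbf t)$ is $L$-good. Indeed, a sequence that violates this would contradict Proposition 5.3 and the continuity of $\ell$. By Corollary 4.4 the difference tends to zero in measure, and by the first bound in (4.7) it does so in $L^1$.

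The second bound in (4.7) lets us replace $n'$ by $n$, at a cost of $C\varepsilon^{1/2}$. Letting $\varepsilon\to0$ proves the first limit. Since
$$\frac1{N^2}\log|Z_n|=\frac1N\sum_{k<n}\frac1N\log|h_k| ,$$
the second limit follows from (4.7) and dominated convergence in $T'$. The function $F=F(\cdot,T)$ is a limit of plurisubharmonic functions, so it has a plurisubharmonic representative. It is continuous in $T$ with values in $L^1_{\rm loc}$, and by (P) the gradients converge in $L^1_{\rm loc}$.

It remains to identify the gradient. Pass to a subsequence with $n'/N\to T'\in[T,T+\varepsilon]$. By (4.3) and Proposition 5.3,
$$-\frac1{N^2}\partial_{t_i}\log Z_{n'}=\frac1N\sum_{k<n'}(Q^i)_{kk}\to\int x^i\,d\mu_{\mathbf t,T'}$$
in measure. Hence $-2\partial_{t_i}F(\cdot,T')=\int x^id\mu_{\mathbf t,T'}$ as distributions. The moments are coefficients in the expansion of $y_0$, so they are continuous in $(\mathbf t,T')$ by Theorem 2.2. Letting $\varepsilon\to0$ gives the formula at $T$.

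Exchanging the roles of $x$ and $y$ shows that the derivatives $\partial_{s_j}F$ are continuous as well. Since $F$ is real, it is of class $C^1$. ∎
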